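\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The Kac Model without a Thermostat:\\ Entropy Decay and Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the entropy decays in the isolated Kac model of $N$ colliding particles. Although the entropy production constant is $2/(N-1)$, every state loses almost all of its entropy by a time asymptotic to $\log N/(4\log2-2)$. This time is optimal, and the transition has a Gaussian profile. For regular states with moments of order $2p>2$ we prove exponential decay with constants independent of $N$, and we find the optimal exponent for every $p$. With ten moments it is twice the limiting spectral gap. The proof rests on an entropy production inequality with an asymptotically sharp constant and an explicit remainder. The same inequality shows that Kac's walk on the sphere has a total variation cutoff from the worst starting point, as conjectured by Jain and Mizgerd.
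\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 82C40, 60J76, 60K35}
\leftline{\footnotesize\qquad Key Words: Kac model, relative entropy, entropy production, cutoff}

\section{Introduction}\label{sec:1}

Kac \cite{Kac} proposed to study the relaxation of a dilute gas through a Markov process that can be analyzed for any number $N$ of particles. Positions are ignored, velocities are scalars, and at random times a random pair of velocities is rotated by a random angle. He asked whether this system equilibrates at a speed that does not deteriorate with $N$. For the spectral gap the answer is yes \cite{Jan,CCL,Mas}. A typical many-particle state, however, has an exponentially large $L^2$ norm, so that the gap by itself gives only a relaxation time of order $N$.

The entropy is extensive and should do better. Villani \cite{Vil} proved that it decays at least at the rate $2/(N-1)$. The states constructed in \cite{CCLLV,Ein} showed that the entropy production admits no linear lower bound uniform in $N$, and Gao, Wang and Xia \cite{GWX} recently proved that Villani's constant is exact. These examples concern the derivative of the entropy at one instant. They do not say how long the decay takes. Better production inequalities hold under further hypotheses on the density \cite{CCE}. For Maxwell molecules and hard spheres with chaotic data, Mischler and Mouhot \cite{MM} proved relaxation uniformly in $N$, with rates that are at best algebraic.

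Bonetto, Loss and Vaidyanathan \cite{BLV} asked which states lose their entropy on a physically reasonable time scale. As a first step they coupled each particle to a thermostat at rate $\mu$, and proved that the entropy then decays at rate $\mu/2$. The thermostat was later replaced by a large finite reservoir that starts in equilibrium \cite{BGLR,BHL}. In all these works the decay comes from a part of the system that is assumed to be thermal. Here we return to the isolated model and make no such assumption.

Let $\Omega_N=\{v\in\R^N:|v|^2=N\}$, with uniform probability measure $\sigma$. A \emph{state} is a probability density $F$ with respect to $\sigma$. We call it \emph{smooth} if it is positive and $C^1$, and \emph{symmetric} if it is invariant under permutations. The master equation is
\begin{equation}\label{E:master}
\frac{\partial F}{\partial t}=-\cL F,\qquad \cL=N(1-Q),\qquad Q=\binom N2^{-1}\sum_{i<j}Q_{ij},
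\end{equation}
where $Q_{ij}$ averages over the rotations of the $(v_i,v_j)$ plane. We write $P_t=e^{-t\cL}$. By \cite{CCL,Mas} the spectral gap of $\cL$ is
\begin{equation}\label{E:gap}
\Lambda_N=\frac12\,\frac{N+2}{N-1}>\frac12,
\end{equation}
and it is attained by a symmetric polynomial. The entropy, the entropy production and the Fisher information are
\[
S(F)=\int F\log F\,d\sigma,\qquad D(F)=\int(\cL F)\log F\,d\sigma,\qquad I(F)=\int F|\nabla\log F|^2d\sigma .
\]
Here $\nabla$ is the gradient on $\Omega_N$, and $\partial_k$ will denote its $k$-th component in $\R^N$.

Our results involve the increasing concave function
\begin{equation}\label{E:lambda}
\lambda(p)=2-4\int_0^{2\pi}|\cos\theta|^{2p}\,\frac{d\theta}{2\pi}=2-\frac{4\,\Gamma(p+\frac12)}{\sqrt\pi\,\Gamma(p+1)} .
\end{equation}
Its values at $p=1,2,3,4,5$ are $0,\frac12,\frac34,\frac{29}{32},\frac{65}{64}$. We also set
\[
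h=\lambda'(1)=4\log2-2,\qquad \kappa^2=-\lambda''(1)=\frac{2\pi^2}3-6+\frac{h^2}2 .
\]

We begin with arbitrary states. The largest fraction of the entropy that can survive until time $t$ is
\[
\eta_N(t)=\sup\Bigl\{\frac{S(P_tF)}{S(F)}:\ 0<S(F)<\infty\Bigr\}.
\]
Villani's theorem makes $\eta_N(t)$ small for $t\gg N$. The true time scale is logarithmic.

\begin{thm}\label{T:all}
For all $N\ge2$ and $t\ge0$ we have $\eta_N(t)\le\sqrt{N/2}\;e^{-t/4}$. Moreover, for every $x\in\R$,
\[
\lim_{N\to\infty}\eta_N\Bigl(\frac{\log N}{h}+x\,\frac{\kappa\sqrt{\log N}}{h^{3/2}}\Bigr)=\Phi(-x),
\]
where $\Phi$ is the standard normal distribution function. The limit is the same if the supremum is restricted to symmetric states.
\end{thm}

In particular, no bound $S(P_tF)\le Ce^{-rt}S(F)$ with $C$ and $r>0$ independent of $N$ can hold for all states. A cutoff of this form was found by Caputo, Quattropani and Sau \cite{CQS} for a Wasserstein distance in energy exchange models, following the work \cite{CDSZ} on repeated averages. What is new in Theorem~\ref{T:all} is that this mechanism governs the contraction of the full $N$-particle entropy.

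The slow states in the proof store much energy in one particle. Among states with extensive Fisher information, concentration of energy is the only obstruction to relaxation in a time of order one.

\begin{prop}\label{P:char}
Let $F^{(N)}$ be smooth states on $\Omega_N$ with $I(F^{(N)})\le LN$. Then
\[
\lim_{t\to\infty}\sup_N\frac{S(P_tF^{(N)})}N=0
\quad\Longleftrightarrow\quad
\lim_{K\to\infty}\sup_N\frac1N\int F^{(N)}\sum_k(v_k^2-K)_+\,d\sigma=0 .
\]
\end{prop}

The implication from right to left combines two known tools, Hauray's coupling \cite{Hau} and the HWI inequality, which is used in a similar way in \cite{MM}. Under a moment bound that argument gives exponential decay, but at a rate below $1/8$. If the spectral gap governs the relaxation of macroscopic states, as Kac hoped, the rate should be $\lim2\Lambda_N=1$. The next theorem shows that this is so when there are enough moments, and finds the rate when there are not. Put
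\[
M_p(F)=\int F\sum_{k=1}^N\bigl(|v_k|^{2p}+|\partial_k\log F|^{2p}\bigr)d\sigma,\qquad \rho(p)=\min\{\lambda(p),1\}.
\]

\begin{thm}\label{T:rate}
Let $p>1$, $L>0$ and $0<r<\rho(p)$. There is $C=C(p,L,r)$ such that, for every $N\ge2$ and every smooth state with $|\nabla\log F|^2\le LN$,
\begin{equation}\label{E:rate}
S(P_tF)\le C\,e^{-rt}M_p(F)\qquad\text{for all }t\ge0 .
\end{equation}
If $r>\rho(p)$ and $L\ge4$, there is no such constant, even for symmetric states.
\end{thm}

For example, let $F$ be proportional to $\prod_kf(v_k)$, where $f>0$ is $C^1$ and $|f'(v)|\le A(1+|v|)f(v)$. Then $|\partial_k\log F|\le3A(1+|v_k|)$, and \eqref{E:rate} gives
\[
\frac1N S(P_tF)\le Ce^{-rt}\int F|v_1|^{2p}d\sigma .
\]
Four moments give every rate below $1/2$, and ten give every rate below $1$. Each particle collides at rate $2$, and $1$ is also the rate found in \cite{BLV} for a thermostat with $\mu=2$. For the nonlinear equation, convergence at a rate close to the linearized gap goes back to \cite{CGT}. Theorem~\ref{T:rate} concerns the $N$-particle law at all times, and it assumes neither chaos nor symmetry. Some hypothesis beyond bounds on the entropy and the velocity moments is necessary; see the remark at the end of Section~\ref{sec:3}.

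The main step is an inequality saying that $D(F)\ge S(F)$ is almost true, up to a remainder that sees only fast particles and gradients above a small threshold. Let $T_s=e^{s\Delta}$ be the heat semigroup of $\Omega_N$, and let
\[
W_K(F)=\int F\sum_k\Bigl[\bigl(|\partial_k\log F|-K^{-3}\bigr)_+^2+v_k^2\,\one_{\{v_k^2>K\}}\Bigr]d\sigma .
\]

\begin{thm}\label{T:prod}
There is an absolute constant $C$ such that, for all integers $N\ge4$ and $K\ge1$ and all smooth states,
\[
D(F)\ge\bigl(1-CK^{-1/2}\bigr)S(F)-CK^{10}\sup_{s\ge0}W_K(T_sF).
\]
\end{thm}

To prove it we apply \eqref{E:gap} to $\sqrt F$ on random subsystems of $K^2$ particles. Where the gradient is small, the conditional law of such a subsystem is close to uniform, although the whole system may be far from equilibrium. We then estimate the remainder by a coupling. A coupling loses a factor of two in the rate when applied to a quadratic quantity such as $I$. Because of the threshold, $W_K$ is controlled by high powers of the gradient, and for these there is no loss.

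Finally we consider deterministic initial velocities. Let $Q^n(v,\cdot)$ be the law of the system after $n$ collisions. Pillai and Smith \cite{PS} proved that the worst-case mixing time of this walk lies between $\frac12N\log N$ and $200N\log N$, and conjectured a cutoff. Put
\[
c_*=\min_{p>1}\frac p{\lambda(p)}\approx3.8916 .
\]
Jain and Mizgerd \cite[Theorem 1.1]{JM} proved that for $v=(\sqrt N,0,\dots,0)$ the total variation distance to $\sigma$ after $\lceil cN\log N\rceil$ collisions tends to $1$ if $c<c_*$ and to $0$ if $c>c_*$. Their upper bound uses the symmetry of this starting point, and they conjectured that it holds for all others. We prove their conjecture.

\begin{thm}\label{T:tv}
We have
\[
\lim_{N\to\infty}\ \sup_{v\in\Omega_N}\bigl\|Q^{\lceil cN\log N\rceil}(v,\cdot)-\sigma\bigr\|_{\TV}=
\begin{cases}1,&0<c<c_*,\\0,&c>c_*.\end{cases}
\]
\end{thm}

Section~\ref{sec:2} sets up the coupling and proves Theorem~\ref{T:all} and Proposition~\ref{P:char}. Theorems~\ref{T:prod} and~\ref{T:rate} are proved in Section~\ref{sec:3}, and Theorem~\ref{T:tv} in Section~\ref{sec:4}. Section~\ref{sec:5} lists some open problems. Constants $C$ may change from line to line, but never depend on $N$, on $K$ or on the time variables.

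\section{Approach to Equilibrium from an Arbitrary State}\label{sec:2}

We use the following standard facts about the heat flow, see \cite{BGL}. It commutes with rotations, hence with $P_t$. For every state of finite entropy,
\begin{equation}\label{E:bruijn}
S(F)-S(T_sF)=\int_0^sI(T_uF)\,du,\qquad S(F)=\int_0^\infty I(T_uF)\,du .
\end{equation}
For $N\ge4$ the Ricci curvature $(N-2)/N$ of $\Omega_N$ is at least $1/2$, so that
\begin{equation}\label{E:lsi}
S(F)\le I(F),\qquad S(T_sF)\le e^{-s}S(F).
\end{equation}
The use of \eqref{E:bruijn} in the Kac model is due to Villani \cite{Vil}; see also \cite{BHL}. For another way of passing from contractive couplings to entropy inequalities on the sphere, see \cite{CS}.

\subsection{Energy Exchange and the Transport of Gradients}

Give each pair $i<j$ a Poisson clock of rate $2/(N-1)$. When it rings, draw a uniform angle $\theta$ and replace $(v_i,v_j)$ by $r_{ij}(\cos\theta,\sin\theta)$, where $r_{ij}=(v_i^2+v_j^2)^{1/2}$. The resulting process $V(t)$ has master equation \eqref{E:master}. With $U=\cos^2\theta$, let the same collision act on a vector $z\in\R^N$ by
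\begin{equation}\label{E:exch}
(z_i,z_j)\longmapsto\bigl(U(z_i+z_j),\,(1-U)(z_i+z_j)\bigr).
\end{equation}
Thus $z(t)=\Pi_tz$, where the random matrix $\Pi_t$ has nonnegative entries and columns of sum one. The sum of the $z_k$ is conserved, and
\[
\bar z:=\frac1N\sum_k|z_k|
\]
cannot increase. We call $z$ \emph{balanced} if $\sum_kz_k=0$. We write $\cG$ for the generator of any process driven by these collisions. Since $\E U^2=3/8$, a balanced vector satisfies
\begin{equation}\label{E:l2}
\cG|z|^2=\frac2{N-1}\sum_{i<j}\Bigl[\frac34(z_i+z_j)^2-z_i^2-z_j^2\Bigr]=-\Lambda_N|z|^2,
\qquad \E|z(t)|^2\le e^{-t/2}|z|^2 .
\end{equation}
This computation underlies the couplings of \cite{Hau,PS}.

The energies $E_k=V_k^2$ evolve by \eqref{E:exch}. Throughout, $V'$ is a second system driven by the same collisions, and $E'$ is its vector of energies. The initial value $V'(0)$ has law $\sigma$ and is independent of everything else. Hence $V'(t)$ has law $\sigma$, and $\E E_k'(t)^n\le C_n$ for every $n$.

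We also let the collisions act on a vector $\xi$ orthogonal to $v$, by
\begin{equation}\label{E:tang}
(\xi_i,\xi_j)\longmapsto\chi_{ij}(\cos\theta,\sin\theta),\qquad \chi_{ij}=\frac{v_i\xi_i+v_j\xi_j}{r_{ij}},
\end{equation}
with $\chi_{ij}=0$ if $r_{ij}=0$. The vector
\[
y_k=v_k\xi_k
\]
is then balanced and evolves by \eqref{E:exch}. Since $\chi_{ij}^2\le\xi_i^2+\xi_j^2$, the norm $|\xi|$ cannot increase, and
\begin{equation}\label{E:dom}
\xi_k(t)^2\le a_k(t),\qquad\text{where } a(t)=\Pi_t\bigl(\xi_1(0)^2,\dots,\xi_N(0)^2\bigr).
\end{equation}
Initial data are always independent of the collisions.

\begin{defin}
A \emph{lift} of a smooth state $F$ is a random pair $(V,\xi)$ such that $V$ has density $F$, $\xi$ is square integrable and orthogonal to $V$, and $\E[\xi\,|\,V]=\nabla\log F(V)$.
\end{defin}

By Jensen's inequality every lift satisfies
\begin{equation}\label{E:jensen}
I(F)\le\E|\xi|^2,\qquad W_K(F)\le\E\sum_k\Bigl[(|\xi_k|-K^{-3})_+^2+E_k\one_{\{E_k>K\}}\Bigr].
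\end{equation}

For $B\subset\{1,\dots,N\}$ with $|B|\ge2$, let $Q_B$ be the average over rotations of the coordinates in $B$. The orbit of $v$ under these rotations is a sphere of radius $r_B=(\sum_{k\in B}v_k^2)^{1/2}$, which we call the $B$-sphere through $v$. Let $\pi_B=\pi_B(v)$ be the orthogonal projection onto its tangent space.

\begin{lem}\label{L:lift}
Let $(V,\xi)$ be a lift of $F$.
\begin{itemize}
\item[(a)] If $R$ is an independent random rotation, then $(RV,R\xi)$ is a lift of the density of $RV$.
\item[(b)] $(V(t),\xi(t))$ is a lift of $P_tF$.
\item[(c)] $I(F)-I(Q_BF)\ge\int F|\pi_B\nabla\log F|^2d\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
The condition on $\E[\xi|V]$ means that $\E[\xi\cdot Y(V)]=\int\nabla F\cdot Y\,d\sigma$ for all bounded measurable $Y:\Omega_N\to\R^N$. This identity is preserved by fixed rotations and by mixtures, which proves (a).

Take $R$ uniform among the rotations of the coordinates in $B$. Then $(RV,R\xi)$ is a lift of $Q_BF$. Since $\pi_B\nabla Q_BF=0$, it remains a lift if we subtract $\pi_B(RV)R\xi=R\,\pi_B(V)\xi$ from its second entry. With $\xi=\nabla\log F(V)$, part (c) now follows from \eqref{E:jensen}. For $B=\{i,j\}$ the modified lift has the law of the outcome of one collision \eqref{E:tang}. Part (b) follows because $P_t$ is a mixture of products of the $Q_{ij}$, none of which increases $\sup|\nabla F|$.
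\end{proof}

The next lemma bounds $\eta_N$ by a quantity that does not involve the state. Its proof contains the classical comparison between the $\chi^2$ and the Dobrushin contraction coefficients, cf.\ \cite{Coh}. We denote the basis vectors of $\R^N$ by $\delta_i$.

\begin{lem}\label{L:dob}
$\eta_N(t)\le d_N(t):=\frac12\,\E\|\Pi_t(\delta_1-\delta_2)\|_1$.
\end{lem}

\begin{proof}
Fix $v$ with no zero coordinate and $\xi\perp v$, and put $u_i=\xi_i/v_i$. For the inner product $\langle u,u'\rangle=\sum_iv_i^2u_iu_i'$ we have $\langle u,\one\rangle=0$ and $\langle u,u\rangle=|\xi|^2$. Since $\xi_k(t)^2=y_k(t)^2/E_k(t)$,
\[
\E|\xi(t)|^2=\langle u,Au\rangle,\qquad A_{ij}=\E\sum_k(\Pi_t)_{ki}\,\frac{(\Pi_t)_{kj}\,v_j^2}{E_k(t)} .
\]
The matrix $A$ is self-adjoint and $A\one=\one$. For any vector $w$,
\[
(Aw)_i-(Aw)_{i'}=\E\sum_k\bigl[(\Pi_t)_{ki}-(\Pi_t)_{ki'}\bigr]\hat w_k,
\]
where each $\hat w_k$ is a weighted average of the entries of $w$. The brackets sum to zero, and all pairs $i\ne i'$ play the same role. So the oscillation of $Aw$ is at most $d_N(t)$ times that of $w$. The eigenvalues of $A$ on $\one^\perp$ are therefore at most $d_N(t)$, and $\E|\xi(t)|^2\le d_N(t)|\xi|^2$.

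By Lemma~\ref{L:lift}(b), $I(P_tF)\le d_N(t)I(F)$ for every smooth state. Apply this to $T_sF$ and integrate over $s$, using \eqref{E:bruijn}.
\end{proof}

\subsection{Following a Unit of Energy}

Place a \emph{marker} on particle $i$. Whenever its carrier collides, the marker goes to the first particle of the pair with probability $U$, and to the second with probability $1-U$. Given the collisions, its position at time $t$ has law $\Pi_t\delta_i$. We call the conditional probability of a path of the marker its \emph{weight}, and we write $e^{-X_t}$ for the weight of the path actually followed up to time $t$. Without conditioning, $X_t$ is a compound Poisson process with jump rate $2$, and
\begin{equation}\label{E:X}
\E e^{-(p-1)X_t}=\exp\bigl(2t(2\E U^p-1)\bigr)=e^{-\lambda(p)t}.
\end{equation}
It has mean $ht$ and variance $\kappa^2t$, and it obeys the central limit theorem. All our lower bounds on the decay times come from the following estimate.

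\begin{lem}\label{L:low}
Let $0<\gamma<1/2$. For $N\ge N_0(\gamma)$, all states $F$, all $K>0$ and all $t\ge0$,
\[
S(P_tF)\ge\gamma\int F\sum_i\E\bigl(v_i^2-Ke^{X_t}\bigr)_+d\sigma-C_\gamma Ne^{-\gamma K}.
\]
\end{lem}

\begin{proof}
Let $\psi(v)=\gamma\sum_k(v_k^2-K)_+$. Let $Z$ be a standard Gaussian vector in $\R^N$ and put $b_N=\sqrt N/\E|Z|$, so that $b_N\to1$. The conditional mean of $b_NZ$ given $Z/|Z|$ has law $\sigma$. As $e^\psi$ is convex,
\[
\int e^\psi d\sigma\le\E e^{\psi(b_NZ)}\le(1+C_\gamma e^{-\gamma K})^N .
\]
The variational formula for the entropy gives $S(P_tF)\ge\E\psi(V(t))-C_\gamma Ne^{-\gamma K}$. Next,
\[
\sum_k(E_k(t)-K)_+=\sum_iE_i(0)\sum_k(\Pi_t)_{ki}\Bigl(1-\frac K{E_k(t)}\Bigr)_+ .
\]
The carrier of the marker started at $i$ has energy at least $E_i(0)e^{-X_t}$. Taking expectations finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
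The first claim follows from Lemma~\ref{L:dob}, the Cauchy--Schwarz inequality and \eqref{E:l2}. Let $t_N$ be the time in the second claim. By the central limit theorem,
\begin{equation}\label{E:clt}
\Pb(X_{t}<\log N+b)\to\Phi(-x)\qquad\text{if } |t-t_N|+|b|=o(\sqrt{\log N}).
\end{equation}

\emph{Lower bound.} Put $E_*=N/\log N$, and let $F$ be the normalized indicator of $\{\max_kv_k^2\ge E_*\}$. This state is symmetric. Under $\sigma$ the density of $v_1$ is $(1-v_1^2/N)^{(N-3)/2}$ times a constant that tends to $(2\pi)^{-1/2}$. Integrating over $[\sqrt{E_*},\sqrt{E_*}+1]$ we find $S(F)\le(1+o(1))E_*/2$. Lemma~\ref{L:low} with $K=\log^2N$ and \eqref{E:clt} give
\[
S(P_{t_N}F)\ge\gamma\,\E\bigl(E_*-Ke^{X_{t_N}}\bigr)_+-o(1)\ge\gamma E_*\bigl(\Phi(-x)-o(1)\bigr).
\]
Letting $\gamma\uparrow1/2$ yields $\liminf\eta_N(t_N)\ge\Phi(-x)$.

\emph{Upper bound.} We estimate $d_N(t_N)$ by the method of \cite{CDSZ,CQS}. Consider two markers that are independent given the collisions. When together they separate at rate $4\E[U(1-U)]=1/2$. When apart they meet at rate $3/(2(N-1))$. So, once they are apart, their probability of being together at any given later time is at most $3/(N+2)$.

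Put $u=(\log N)^{1/4}$ and $t=t_N-u$. For $i=1,2$ write $\Pi_t\delta_i=w^i+l^i$, where $w^i$ is the contribution of the paths of weight larger than $1/N$. The quantity $|l^i|^2$ is the conditional probability that two markers started at $i$ follow paths of weight at most $1/N$ and end together. Separating equal from distinct paths,
\[
\E|l^i|^2\le\frac1N+\frac3{N+2}\le\frac4N .
\]

Let $\beta_i=\|w^i\|_1$. By \eqref{E:clt}, $\E\beta_i\to\Phi(-x)$. Also $\E\beta_i^2=\Pb(X_t<\log N,\ \tilde X_t<\log N)$, where $X$ and $\tilde X$ belong to the two markers. The expected number of collisions that involve both markers is at most $\int_0^t(2e^{-s/2}+C/N)\,ds=O(1)$. Delete the jumps of $\tilde X$ at these collisions, and insert fresh independent jumps at the same predictable rate. This changes $\tilde X_t$ by $O(1)$ in $L^1$. The two processes are now compound Poisson in a common filtration and never jump together, so they are independent. Hence $\E\beta_i^2\to\Phi(-x)^2$, and $\beta_i\to\Phi(-x)$ in $L^2$.

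The vector $z=l^1-l^2+(\beta_1-\beta_2)\one/N$ is the projection of $l^1-l^2$ onto the balanced vectors, so $\E|z|^2\le8/N$. It differs from $\Pi_t(\delta_1-\delta_2)$ by at most $\beta_1+\beta_2+|\beta_1-\beta_2|$ in $\ell^1$. Let the collisions act for the remaining time $u$. By \eqref{E:l2},
\[
2d_N(t_N)\le\E\bigl[\beta_1+\beta_2+|\beta_1-\beta_2|\bigr]+\sqrt8\,e^{-u/4}\longrightarrow2\Phi(-x).
\]
Lemma~\ref{L:dob} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:char}]
Write $F=F^{(N)}$ and $m_N(K)=N^{-1}\int F\sum_k(v_k^2-K)_+d\sigma$. Let $V(0)$ have density $F$. Truncate its energies at $K$ and spread the excess evenly over all particles. The resulting vector $\tilde E$ satisfies $\E\|E(0)-\tilde E\|_1\le2Nm_N(K)$ and $\E|\tilde E-E'(0)|^2\le(K+4)N$. Once particle $k$ has collided, $V_k$ and $V'_k$ have the same sign, so that $(V_k-V_k')^2\le|E_k-E_k'|$. By \eqref{E:l2},
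\[
\frac1N\E|V(t)-V'(t)|^2\le2m_N(K)+\sqrt{K+4}\,e^{-t/4}+4e^{-2t}.
\]
On a manifold of nonnegative curvature, the HWI inequality \cite[Corollary 20.13]{OT} bounds $S$ by $\sqrt I$ times the quadratic Wasserstein distance to $\sigma$. Since $I(P_tF)\le I(F)\le LN$, we get
\[
S(P_tF)\le\frac\pi2\bigl(LN\,\E|V(t)-V'(t)|^2\bigr)^{1/2}.
\]
This proves the implication from right to left.

Conversely, suppose that $\sup_Nm_N(R)>m>0$ for all $R$. Given $t$ and $K$, choose $R\ge N_0(1/4)$ with $\Pb(Ke^{X_t}\le R)\ge1/2$, and then $N$ with $m_N(R)>m$. Necessarily $N>R$, and Lemma~\ref{L:low} gives $S(P_tF^{(N)})/N\ge m/8-Ce^{-K/4}$. As $K$ is arbitrary, $\sup_NS(P_tF^{(N)})/N\ge m/8$ for all $t$.
\end{proof}

\section{Approach to Equilibrium at the Optimal Rate}\label{sec:3}

\subsection{Entropy Production}

In the next lemma, integrals and variances refer to the uniform probability measure on the unit sphere $S^{m-1}$, $m\ge3$, and $\Ent f=\int f\log f-(\int f)\log\int f$.

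\begin{lem}\label{L:local}
There is an absolute constant $C$ such that, for every positive $f\in C^1(S^{m-1})$ and $0<\delta\le1$,
\[
\Ent f\le(2+C\delta)\Var\sqrt f+\frac C\delta\int\bigl(|\nabla f|-\delta f\bigr)_+ .
\]
\end{lem}

\begin{proof}
We first show that every Lipschitz function $w\ge0$ satisfies
\begin{equation}\label{E:l1}
\Ent w\le\pi\int|\nabla w| .
\end{equation}
The measure $\mu(\alpha)$ of a cap of radius $\alpha$ is log-concave in $\alpha$, because $\sin^{m-2}\alpha$ is. Since $\mu(\pi)=1$, this gives $\mu\log(1/\mu)\le\pi\mu'$. By the isoperimetric inequality on the sphere, $\Ent\one_A$ is thus at most $\pi$ times the perimeter of $A$. The functional $\Ent$ is convex and homogeneous of degree one, so $\Ent w\le\int_0^\infty\Ent\one_{\{w>u\}}du$. The co-area formula yields \eqref{E:l1}.

We may assume $\int f=1$. Put $j=(|\nabla f|-\delta f)_+$ and $J=\int j$. Let $x_0,x_1$ be independent uniform points, and let $(x_u)_{0\le u\le1}$ be the shortest geodesic between them, run at constant speed. Gronwall's inequality gives
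\[
f(x_1)\le e^{\pi\delta}\Bigl(f(x_0)+\pi\int_0^1j(x_u)\,du\Bigr).
\]
By rotation invariance each $x_u$ is uniform. Averaging first over $x_0$ and then over $x_1$, we obtain
\begin{equation}\label{E:excess}
\int(f-e^{\pi\delta})_+\le CJ .
\end{equation}

Let $a=e^{2\pi\delta}$ and $w=(f-a)_+$. By \eqref{E:excess}, $\int_{\{f>a\}}f\le CJ/\delta$. Since $\int w\le1$, we deduce from \eqref{E:l1} that
\[
\int w\log w\le\Ent w\le\pi\Bigl(J+\delta\int_{\{f>a\}}f\Bigr)\le CJ .
\]
On $\{f>a\}$, convexity gives $f\log f\le w\log w+a\log a+f\log2\le w\log w+Cf$. This set therefore contributes at most $CJ/\delta$ to $\Ent f=\int(f\log f-f+1)$.

The function $2x^2\log x-x^2+1$ has a double zero at $x=1$, and its second derivative is $4+4\log x$. Hence $f\log f-f+1\le2(1+\pi\delta)(\sqrt f-1)^2$ on $\{f\le a\}$. Finally, put $b=1-\int\sqrt f$. Then $b\le2b-b^2=\Var\sqrt f\le1$, and $b\le\int(f-1)_+\le C(\delta+J)$ by \eqref{E:excess}. It follows that
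\[
\int(\sqrt f-1)^2=\Var\sqrt f+b^2\le(1+C\delta)\Var\sqrt f+CJ . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prod}]
Since $D\ge0$, we may assume $K\ge40$. Put
\[
m=\min\{N,K^2\},\qquad\tau=K^{-3},\qquad\delta=2K^{-1/2},\qquad g=\nabla\log F .
\]
Let $w_k=(|g_k|-\tau)_+^2+v_k^2\one_{\{v_k^2>K\}}$ and $w=\sum_kw_k$, so that $W_K(F)=\int Fw\,d\sigma$. Let $\E_B$ denote the average over subsets $B$ of size $m$, and let $g_B=(g_k)_{k\in B}$. We estimate from both sides the quantity
\[
\Sigma=\frac Nm\,\E_B\bigl[S(F)-S(Q_BF)\bigr].
\]

\emph{Upper bound.} As in Caputo's treatment of the gap \cite{Cap}, write $\cL=\frac Nm\E_B\cL_B$, where $\cL_B$ is the Kac operator of the $m$ particles in $B$. The inequality $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$, and \eqref{E:gap} on each $B$-sphere, give
\begin{equation}\label{E:sqrt}
D(F)\ge4\int\sqrt F\,\cL\sqrt F\,d\sigma\ge\frac{2N}m\,\E_B\int\bigl(\sqrt F-Q_B\sqrt F\bigr)^2d\sigma .
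\end{equation}
Lemma~\ref{L:local}, applied on each $B$-sphere, gives
\[
S(F)-S(Q_BF)\le(2+C\delta)\int\bigl(\sqrt F-Q_B\sqrt F\bigr)^2d\sigma+\frac C\delta\int F\bigl(r_B|g_B|-\delta\bigr)_+d\sigma .
\]
If $v_k^2\le K$ and $|g_k|\le2\tau$ for all $k\in B$, then $r_B|g_B|\le2m\sqrt K\tau\le\delta$. Otherwise $w_B:=\sum_{k\in B}w_k\ge\tau^2$, and
\[
2r_B|g_B|\le r_B^2+|g_B|^2\le mK+2m\tau^2+2w_B\le5K^9w_B .
\]
As $\frac Nm\E_Bw_B=w$, we conclude from \eqref{E:sqrt} that
\begin{equation}\label{E:up}
\Sigma\le(1+C\delta)D(F)+CK^{10}W_K(F).
\end{equation}

\emph{Lower bound.} We claim that, at every point with no zero coordinate,
\begin{equation}\label{E:point}
\frac Nm\,\E_B|\pi_Bg|^2\ge\Bigl(1-\frac{40}K\Bigr)|g|^2-16w .
\end{equation}
If $m=N$ then $\pi_Bg=g$, so assume $m=K^2<N$. Let $H=\{k:v_k^2>K\}$ and $\beta=N^{-1}\sum_Hv_k^2$, so that $\beta\le\min\{1,w/N\}$. From $g_k^2\le2(|g_k|-\tau)_+^2+2\tau^2$ we get
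\[
\sum_Hg_k^2\le2w,\qquad\beta|g|^2\le4w .
\]
The second bound proves \eqref{E:point} when $\beta>1/4$. Assume then that $\beta\le1/4$. With $y_k=v_kg_k$,
\[
|\pi_Bg|^2=|g_B|^2-\Theta_B,\qquad\Theta_B=r_B^{-2}\Bigl(\sum_By_k\Bigr)^2\le|g_B|^2,
\]
and we have to estimate $\frac Nm\E_B\Theta_B$.

Conditionally on $k\in B$, the sum of $v_l^2$ over $l\in B\setminus(H\cup\{k\})$ has mean at least $(m-1)(\frac34-\frac1K)\ge\frac23m$ and variance at most $mK$. By Chebyshev's inequality, the conditional probability that $r_B^2<m/2$ is at most $36/K$. The sets with $r_B^2<m/2$ therefore contribute at most $36|g|^2/K$. For all other sets,
\[
\Theta_B\le2\sum_{B\cap H}g_k^2+\frac4m\Bigl(\sum_{B\setminus H}y_k\Bigr)^2 .
\]
Since $\sum_ky_k=0$, we have $(\sum_{H^c}y_k)^2=(\sum_Hy_k)^2\le N\beta\sum_Hg_k^2$, and so
\[
\E_B\Bigl(\sum_{B\setminus H}y_k\Bigr)^2\le\frac mN\sum_{H^c}y_k^2+\frac{m^2}{N^2}\Bigl(\sum_{H^c}y_k\Bigr)^2\le\frac{mK}N|g|^2+\frac{m^2\beta}N\sum_Hg_k^2 .
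\]
Altogether $\frac Nm\E_B\Theta_B\le\frac{40}K|g|^2+3\sum_Hg_k^2$, which proves \eqref{E:point}.

By \eqref{E:bruijn}, $S(F)-S(Q_BF)=\int_0^\infty[I(T_sF)-I(Q_BT_sF)]\,ds$, and the integrand is nonnegative. Keep only $s\le K$, and apply Lemma~\ref{L:lift}(c) and \eqref{E:point} to $T_sF$. With \eqref{E:bruijn} and \eqref{E:lsi} we find
\[
\Sigma\ge\Bigl(1-\frac{40}K\Bigr)(1-e^{-K})S(F)-16K\sup_sW_K(T_sF).
\]
Comparison with \eqref{E:up} proves the theorem.
\end{proof}

Since $\frac d{dt}S(P_tF)=-D(P_tF)$, the theorem has the following consequence. Let $r'<1$ and $K\ge K_0(r')$. If $\omega_K$ is continuous and $W_K(P_uT_sF)\le\omega_K(u)$ for all $s\ge0$ and $u\le t$, then
\begin{equation}\label{E:duhamel}
S(P_tF)\le e^{-r't}S(F)+CK^{10}\int_0^te^{-r'(t-u)}\omega_K(u)\,du .
\end{equation}

\subsection{Decay of the Remainder}

For $0\le p\le q$ let
\[
\varphi_{p,q}(x)=\min\{|x|^p,|x|^q\}.
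\]
This function is nondecreasing in $|x|$. It satisfies $\varphi_{p,q}(ux)\le u^p\varphi_{p,q}(x)$ for $0\le u\le1$, and $\varphi_{p,q}(ux)\le u^q\varphi_{p,q}(x)$ for $u\ge1$. We start with a moment inequality of Povzner type. A related inequality for a dual process is used in \cite{JM}.

\begin{lem}\label{L:povzner}
Let $1<p\le q$, $r<\lambda(p)$ and $\varphi=\varphi_{p,q}$. For all $N\ge2$ and $z\in\R^N$,
\[
\cG\sum_k\varphi(z_k)\le-r\sum_k\varphi(z_k)+C_{p,q,r}\,N\varphi(\bar z).
\]
\end{lem}

\begin{proof}
The left side is at most $\frac{4\E U^p}{N-1}\sum_{i<j}\varphi(z_i+z_j)-2\sum_k\varphi(z_k)$. Fix $0<\eps<1$, and name the indices of each pair so that $|z_j|\le|z_i|$. We always have $\varphi(z_i+z_j)\le2^q\varphi(z_i)$, and the factor improves to $(1+\eps)^q$ if $|z_j|\le\eps|z_i|$. When $|z_i|>\bar z/\eps^2$, at most $\eps N$ indices $j$ violate the last condition. Hence
\[
\sum_{i<j}\varphi(z_i+z_j)\le\bigl[(N-1)(1+\eps)^q+2^q\eps N\bigr]\sum_k\varphi(z_k)+2^q\eps^{-2q}N^2\varphi(\bar z).
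\]
Since $2-4\E U^p=\lambda(p)$, it suffices to take $\eps$ small.
\end{proof}

The point of the next lemma is that for large $q$ the last term does not limit the rate.

\begin{lem}\label{L:moment}
Let $p>1$ and $0<r<\lambda(p)$. There are $q\ge\max\{p,4\}$ and $C$, depending only on $p$ and $r$, such that for $N\ge q$ and every balanced $z$,
\[
\E\Bigl[\sum_k\varphi_{p,q}(z_k(t))+N\bar z(t)^q\Bigr]\le C(1+\bar z)^q\,e^{-rt}\sum_k|z_k|^p .
\]
\end{lem}

\begin{proof}
Fix $r'\in(r,\lambda(p))$ and let $A=N^{-1}\sum_k|z_k|^p$. Lemma~\ref{L:povzner} gives $\cG A\le-r'A+C_1\bar z^p$, where $C_1$ depends only on $p$ and $r'$. Put $\Psi=\bar z^{q-p}A+\bar z^q$. As $\bar z$ never increases,
\begin{equation}\label{E:lyap}
\cG\Psi+r\Psi\le-(r'-r)\bar z^{q-p}A+(C_1+r)\bar z^q+\cG\bar z^q,\qquad\cG\bar z^q\le0 .
\end{equation}
Thus $\cG\Psi\le-r\Psi$ whenever $A\ge C_2\bar z^p$, where $C_2=(C_1+r)/(r'-r)$.

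Suppose that $A<C_2\bar z^p$. Since $z$ is balanced, $N^{-1}\sum_kz_k\one_{\{z_k\ge\bar z/4\}}\ge\bar z/4$. By H\"older's inequality, at least $c_1N$ indices satisfy $z_k\ge\bar z/4$, where $c_1>0$ depends only on $p$ and $C_2$. Likewise at least $c_1N$ indices satisfy $z_k\le-\bar z/4$. Collisions between the two groups occur at rate at least $2c_1^2N$, and each multiplies $\bar z$ by at most $1-1/(2N)$. For $N\ge q$ we get
\[
\cG\bar z^q\le-2c_1^2N\bigl(1-e^{-q/(2N)}\bigr)\bar z^q\le-\tfrac12c_1^2q\,\bar z^q .
\]
Choose $q$ with $\frac12c_1^2q\ge C_1+r$. Then \eqref{E:lyap} gives $\cG\Psi\le-r\Psi$ in this case too.

It follows that $\E\bar z(t)^q\le e^{-rt}\Psi\le2e^{-rt}\bar z^{q-p}A$. Now apply Lemma~\ref{L:povzner} to $\varphi_{p,q}$ with rate $r'$, use $\varphi_{p,q}(\bar z)\le\bar z^q$, and integrate in time.
\end{proof}

\begin{cor}\label{C:hot}
Let $p,r,q$ be as in Lemma~\ref{L:moment} and $N\ge q$. Let $a\in[0,\infty)^N$ satisfy $\bar a\le L$, and put $a(t)=\Pi_ta$. For all $K\ge2$ and $n\ge1$,
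\[
\E\sum_ka_k(t)\one_{\{a_k(t)>K\}}\le C_{p,r,L,n}\Bigl(e^{-rt}\sum_ka_k^p+NK^{-n}\Bigr).
\]
\end{cor}

\begin{proof}
The vector $z=a-\bar aE'(0)$ is balanced, $\bar z\le2L$, and $\E\sum_k|z_k|^p\le C\sum_ka_k^p$. At time $t$,
\[
a_k\one_{\{a_k>K\}}\le2LE_k'\one_{\{2LE_k'>K\}}+2\varphi_{p,q}(z_k).
\]
Use the moments of $E_k'$ for the first term and Lemma~\ref{L:moment} for the second.
\end{proof}

Lemma~\ref{L:moment} applies to $y_k=v_k\xi_k$. To pass from $y$ to $\xi$ we must show that slow particles do no harm.

\begin{lem}\label{L:cold}
Let $0\le\ell\le2\le q$, $\varphi=\varphi_{\ell,q}$ and $c_0=2^{-q-3}$. There are $b_0\in(0,1)$ and $C$, depending only on $q$, such that for $N\ge4$, $0<b\le b_0$ and every initial pair $(v,\xi)$,
\[
\E\sum_k\varphi(\xi_k(t))\le e^{-t}Z+C\int_0^te^{-(t-u)}\Bigl[b^{-q/2}\,\E\sum_k\varphi(y_k(u))+Z\,\vartheta(u)\Bigr]du .
\]
Here $Z=N+|\xi|^2$ and $\vartheta(u)=\Pb(\bar z(u)>c_0b)+b^{c_0N/4}$, with $z=E-E'$.
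\end{lem}

\begin{proof}
Call particle $k$ slow if $E_k<b$, and let $\nu$ be the fraction of slow particles. By \eqref{E:tang},
\[
\cG\sum_k\varphi(\xi_k)\le-2\sum_k\varphi(\xi_k)+\frac4{N-1}\sum_{i<j}\varphi(\chi_{ij}).
\]
If $i$ and $j$ are both slow, we use $\varphi(\chi_{ij})\le2^q(\varphi(\xi_i)+\varphi(\xi_j))$. Otherwise $r_{ij}^2\ge b$, and $\varphi(\chi_{ij})\le2^qb^{-q/2}(\varphi(y_i)+\varphi(y_j))$. Since $\sum_k\varphi(\xi_k)\le Z$ at all times,
\begin{align*}
\cG\sum_k\varphi(\xi_k)&\le-(2-2^{q+2}\nu)\sum_k\varphi(\xi_k)+Cb^{-q/2}\sum_k\varphi(y_k)\\
&\le-\sum_k\varphi(\xi_k)+CZ\one_{\{\nu>2c_0\}}+Cb^{-q/2}\sum_k\varphi(y_k).
\end{align*}

It remains to show that $\Pb(\nu(u)>2c_0)\le\vartheta(u)$. A slow particle has $|z_k|>b$ or $E'_k<2b$. So $\nu>2c_0$ implies that $\bar z>c_0b$, or that at least $j=\lceil c_0N\rceil$ of the $E_k'$ are less than $2b$. Under $\sigma$, any $j\le N-2$ coordinates have a joint density bounded by $(2\pi)^{-j/2}$. The second event thus has probability at most $2^N(2b)^{j/2}$, which is at most $b^{c_0N/4}$ if $b_0$ is small.
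\end{proof}

\subsection{Proof of Theorem~\ref{T:rate}}

Fix $r_1$ and $r'$ with $r<r_1<\rho(p)$ and $r_1<r'<1$. Let $q$ be given by Lemma~\ref{L:moment} for $p$ and $r_1$, and set
\[
\eps=\frac{r_1-r}{4q+11},\qquad n=3q+11+\frac1\eps,\qquad N_0=\max\{q,4n/c_0\}.
\]
If $N<N_0$, the gradient bound gives $F\le C$. Then $S(P_tF)\le\|P_tF-1\|_2^2\le Ce^{-t}$ by \eqref{E:gap}, which suffices because $M_p(F)\ge N$. From now on $N\ge N_0$.

Start from a deterministic pair $(v,\xi)$ with $|\xi|^2\le LN$, and let $M=\sum_k(|v_k|^{2p}+|\xi_k|^{2p})\ge N$. Initially $\bar y\le\sqrt L$ and $\sum_k|y_k|^p\le M$, while $z=E-E'$ satisfies $\bar z\le2$ and $\E\sum_k|z_k|^p\le CM$. Let $K$ be a large integer. Apply Lemma~\ref{L:cold} with $b=1/K$ and $\varphi=\varphi_{0,q}\le\varphi_{p,q}$. By Lemma~\ref{L:moment},
\[
\E\sum_k\varphi(y_k(u))\le CMe^{-r_1u},\qquad\vartheta(u)\le CK^q\frac MNe^{-r_1u}+K^{-n}.
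\]
Since $r_1<1$ and $Z\le CN$, we obtain
\[
\E\sum_k\varphi(\xi_k(u))\le C\bigl(K^qMe^{-r_1u}+NK^{-n}\bigr).
\]
By \eqref{E:dom},
\[
(|\xi_k|-K^{-3})_+^2\le K^{3q+1}\varphi(\xi_k)+a_k\one_{\{a_k>K\}}.
\]
Corollary~\ref{C:hot}, applied to $a$ and to $E$, now shows that at time $u$
\begin{equation}\label{E:rem}
\E\sum_k\Bigl[(|\xi_k|-K^{-3})_+^2+E_k\one_{\{E_k>K\}}\Bigr]\le C\bigl(K^{4q+1}Me^{-r_1u}+NK^{3q+1-n}\bigr).
\end{equation}

Next we construct a lift of $T_sF$. The Laplacian of $\Omega_N$ is $1/N$ times the sum of the squared generators of the rotations of the coordinate planes. Let $R_s$ be the corresponding Brownian motion on $SO(N)$, and let $V$ be independent of it with density $F$. By Lemma~\ref{L:lift}(a), $(R_sV,R_s\nabla\log F(V))$ is a lift of $T_sF$. Its second entry has squared norm at most $LN$. On $\Omega_N$,
\[
\Delta|v_k|^{2p}\le2p(2p-1)|v_k|^{2p-2}-2p|v_k|^{2p}\le C-|v_k|^{2p}.
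\]
Since $\sum_k|x_k|^{2p}\ge N$ for $x\in\Omega_N$, this gives $\E\sum_k|(R_sx)_k|^{2p}\le C\sum_k|x_k|^{2p}$. By homogeneity the same holds for all $x\in\R^N$. So for this lift $\E M\le CM_p(F)$, uniformly in $s$.

By Lemma~\ref{L:lift}(b) and \eqref{E:jensen}, $W_K(P_uT_sF)$ is bounded by the right side of \eqref{E:rem} with $M_p(F)$ in place of $M$. Also $S(F)\le LN$ by \eqref{E:lsi}. Hence \eqref{E:duhamel} gives
\[
S(P_tF)\le CM_p(F)\bigl(K^{4q+11}e^{-r_1t}+K^{-1/\eps}\bigr)
\]
for all integers $K\ge K_0$. The choice $K=\lceil K_0e^{\eps t}\rceil$ proves \eqref{E:rate}.

We turn to optimality. If $r>1$, fix $N$ with $2\Lambda_N<r$. Let $F=1+\psi$, where $\psi$ is a small multiple of the gap eigenfunction. Then $S(P_tF)\sim\frac12\|\psi\|_2^2e^{-2\Lambda_Nt}$ as $t\to\infty$, and \eqref{E:rate} fails.

If $r>\lambda(p)$, let $G$ be the state proportional to $\sum_ke^{v_k^2}$, and put
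\[
F=1-N^{1-p}+N^{1-p}G .
\]
The components of the spherical gradient of $v_j^2$ are bounded by $2|v_k|$, so $|\partial_k\log F|\le2|v_k|$. Hence $|\nabla\log F|^2\le4N$ and $M_p(F)\le CN$. Under the state proportional to $e^{v_1^2}$, the variable $v_1^2/N$ concentrates at the maximum point $1/2$ of $x+\frac12\log(1-x)$. Thus, under $G$, some particle has energy at least $N/3$ with probability tending to one.

Let $K=\log^2N$ and define $t$ by $\lambda'(p)t=\log(N/(6K))$. Tilt the law of $X$ by the density $e^{-(p-1)X_t+\lambda(p)t}$, see \eqref{E:X}. Under the tilted law $X_t$ has mean $\lambda'(p)t$, and it lies in $[\lambda'(p)t-\sqrt t,\lambda'(p)t]$ with probability bounded away from zero. Therefore
\[
\Pb\bigl(Ke^{X_t}\le N/6\bigr)\ge N^{p-1}e^{-\lambda(p)t-o(t)}.
\]
Lemma~\ref{L:low} gives $S(P_tF)\ge Ne^{-\lambda(p)t-o(t)}$ as $N\to\infty$, which contradicts \eqref{E:rate}. \qed

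\begin{xrem}
Bounds on the entropy and on the velocity moments do not suffice for any decay uniform in $N$. Fix $N$, let $G$ be the normalized indicator of $\{\sum_{k\ge2}v_k^2\le e^{-R}\}$, and put $F=1-R^{-1}+R^{-1}G$. As $R\to\infty$, the moments of $F$ tend to their equilibrium values, and $S(F)\le S(G)/R\to(N-1)/2$.

On average, a marker started at particle $1$ can reach at most $e^{2t}$ particles by time $t$. Under $G$, all others still have energy at most $e^{-R}$. The variational formula with the test function $-\frac14\sum_k\log(v_k^2/N)$ gives $S(P_tG)\ge\frac R4(N-e^{2t})-C_N$, with $C_N$ independent of $R$. Since $S(P_tF)\ge S(P_tG)/R-o(1)$, we find $\liminf_RS(P_tF)\ge(N-e^{2t})/4$.
\end{xrem}

\section{Cutoff in Total Variation}\label{sec:4}

The case $c<c_*$ of Theorem~\ref{T:tv} is contained in the theorem of Jain and Mizgerd quoted in the introduction. For the other case we work first in continuous time. Fix
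\[
c_*<c<4,\qquad t=c\log N,\qquad s_0=N^{-1/4},\qquad s_1=\exp(-\log^3N).
\]
Let $v\in\Omega_N$ be arbitrary, and let $G_s$ be the heat kernel at time $s$ with pole $v$. All estimates below hold for large $N$, uniformly in $v$. We show that $G_{s_1}$ has lost its entropy by time $t$, and then that the evolution cannot distinguish $G_{s_1}$ from the point mass at $v$.

\begin{lem}\label{L:four}
For large $N$, every balanced $z$ satisfies $\E|z(u)|^4\le Ce^{-0.9u}|z|^4$ for all $u\ge0$.
\end{lem}

\begin{proof}
Let $Y=\sum_kz_k^4\le|z|^4$. Since $\lambda(4)>0.905$, Lemma~\ref{L:povzner} gives $\cG Y\le-0.905\,Y+C|z|^4/N$. A collision changes $|z|^2$ by at most $z_i^2+z_j^2$, so \eqref{E:l2} gives $\cG|z|^4\le-|z|^4+4Y$. For large $N$, the function $\Psi=|z|^4+800Y$ therefore satisfies $\cG\Psi\le-0.9\Psi$.
\end{proof}

\begin{prop}\label{P:heat}
$S(P_tG_{s_1})\to0$ as $N\to\infty$.
\end{prop}

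\begin{proof}
A point with density $G_s$ can be written as $V=v\cos\alpha+\omega\sin\alpha$, where $\omega$ is uniform on $\Omega_N\cap v^\perp$ and independent of $\alpha\in[0,\pi]$. As $G_s$ depends only on $\alpha$,
\[
\xi:=\nabla\log G_s(V)=\zeta\,(\omega\cos\alpha-v\sin\alpha)
\]
for a scalar $\zeta=\zeta(\alpha)$. For every $n\ge1$,
\begin{equation}\label{E:heatmom}
\E|\zeta|^n\le C_ns^{-n/2},\qquad\E|\sin\alpha|^n\le C_ns^{n/2}.
\end{equation}
For the first bound we use Bismut's formula \cite[Chapter 8]{Hsu}. On a sphere, it expresses the logarithmic gradient of the heat kernel with respect to its pole as the conditional mean, given $V$, of a centered Gaussian vector in $\R^{N-1}$ with covariance at most $(2s)^{-1}$ times the identity. That gradient has norm $\sqrt N|\zeta|$, so Jensen's inequality applies. For the second bound, $f=1-\cos\alpha$ satisfies $\Delta f\le1$ and $|\nabla f|^2\le2f$. Hence $\Delta f^j\le C_jf^{j-1}$, and $\E f^j\le C_js^j$ by induction on $j$. Finally $\sin^2\alpha\le2f$.

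We evolve the lift $(V,\xi)$. The vector $y$ is the sum of two balanced vectors,
\[
y_k^{(1)}=\zeta\sin\alpha\cos\alpha\,(\omega_k^2-v_k^2),\qquad y_k^{(2)}=\zeta\cos2\alpha\;v_k\omega_k .
\]
We have $\|y^{(1)}\|_1\le2N|\zeta\sin\alpha|$, and by \eqref{E:heatmom} each moment of $\zeta\sin\alpha$ is bounded uniformly in $s$ and $N$. Since $\E\omega_k^2\le2$, we also have $\E|y^{(2)}|^2\le CN/s$.

The strictly concave function $\lambda(p)-p/4$ vanishes at $p=2$ and $p=3$. So the minimum defining $c_*$ is attained at some $p\in(2,3)$. Fix $r$ with $p/c<r<\lambda(p)<3/4$, and let $q$ be given by Lemma~\ref{L:moment}. That lemma and \eqref{E:l2} give
\begin{align}
\E|y(u)|^2&\le C\bigl(N^2+N/s\bigr)e^{-u/2},\label{E:y2}\\
\E\sum_k\varphi_{2,q}(y_k(u))&\le C\bigl(N^pe^{-ru}+(N/s)e^{-u/2}\bigr),\label{E:yq}
\end{align}
where in \eqref{E:yq} we used $\varphi_{2,q}(y_k)\le2^q\bigl(\varphi_{p,q}(y_k^{(1)})+|y_k^{(2)}|^2\bigr)$.

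We apply Lemma~\ref{L:cold} twice, conditionally on $(V,\xi)$, with $b$ equal to the constant $b_0$. The vector $z=E-E'$ satisfies $|z(0)|^2\le2N^2$ and $\bar z^4\le|z|^4/N^2$. By Lemma~\ref{L:four},
\[
\vartheta(u)\le CN^2e^{-0.9u}\qquad\text{for }u\le4\log N,
\]
whatever the initial velocities. In this range $Ne^{-u/2}\le N^3e^{-0.9u}$. Moreover $\E Z\le CN(1+1/s)$.

First take $\varphi=\varphi_{2,2}$. By \eqref{E:y2} and \eqref{E:jensen}, and because $c>3.8$,
\[
I(P_tG_s)\le C\bigl[(1+1/s)N^3e^{-0.9t}+N^2e^{-t/2}\bigr]\le C\bigl[(1+1/s)N^{-0.4}+N^{0.1}\bigr].
\]
Integrating over $s_1\le s\le s_0$ and using \eqref{E:bruijn}, we get
\begin{equation}\label{E:fine}
S(P_tG_{s_1})-S(P_tG_{s_0})\le C\bigl(N^{-0.4}\log^3N+N^{-0.15}\bigr)\longrightarrow0 .
\end{equation}

Next take $\varphi=\varphi_{2,q}$, and note that $(|x|-K^{-3})_+^2\le K^{3q}\varphi(x)$. Use \eqref{E:yq}, and Corollary~\ref{C:hot} for the energies. For $s\ge s_0$, $u\le t$ and any fixed $n$, this gives
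\[
W_K(P_uG_s)\le CK^{3q}\bigl(N^pe^{-ru}+N^{3.25}e^{-0.9u}\bigr)+CNK^{-n}.
\]
We have $T_sG_{s_0}=G_{s_0+s}$ and $S(G_{s_0})\le I(G_{s_0})\le CN^{5/4}$. So \eqref{E:duhamel} with $r'=0.95$ yields
\[
S(P_tG_{s_0})\le CN^{5/4}e^{-0.95t}+CK^{3q+10}\bigl(N^{p-rc}+N^{-0.15}\bigr)+CNK^{10-n}.
\]
Recall that $p<rc$. Take $K=\lceil N^\eps\rceil$ with $\eps$ small, and then $n$ large. The right side tends to zero, and \eqref{E:fine} completes the proof.
\end{proof}

Let $P_u(v,\cdot)$ be the law of $V(u)$ when $V(0)=v$. The following coupling is a variant of those of Smith \cite{Smi} and of Pillai and Smith \cite{PS}.

\begin{lem}\label{L:couple}
Let $u=3\log N$. Then $\|P_u(v,\cdot)-P_u(\tilde v,\cdot)\|_{\TV}\to0$, uniformly over $v,\tilde v\in\Omega_N$ with $\sum_k|v_k^2-\tilde v_k^2|\le s_1^{1/3}$.
\end{lem}

\begin{proof}
We first show that, for the system started at $v$, with probability $1-o(1)$,
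\begin{equation}\label{E:minE}
E_k(u')\ge\exp(-C\log^2N)\qquad\text{for all $k$ and all }u'\in[2\log N,3\log N].
\end{equation}
Start a marker on a particle of energy at least $1$. The number of particles it can reach jumps from $j$ to $j+1$ at rate $2j(N-j)/(N-1)$. The time needed to reach all of them has mean at most $1+\log N$ and bounded variance, so it is below $2\log N$ with probability $1-o(1)$. The expected number of marker paths that complete $j$ collisions by time $u$ is at most $(4u)^j/j!$, which tends to zero for $j=\lceil40\log N\rceil$. Finally, $\Pb(\min\{U,1-U\}<N^{-4})\le CN^{-2}$, so with probability $1-o(1)$ this happens at no collision before time $u$. On the intersection of the three good events, every particle is reached by a path of weight at least $N^{-4\lceil40\log N\rceil}$. This proves \eqref{E:minE}.

Drive both systems with the same collisions until time $2\log N$. The difference $z=\tilde E-E$ of their energies is then balanced, with $\|z\|_1\le s_1^{1/3}$. During the remaining time we use the same colliding pairs, and the same signs for the outgoing velocities. Condition on the sequence of these pairs. They form a random graph with independent edges of probability $(2+o(1))\log N/N$, which is connected with probability $1-o(1)$. Choose a spanning tree, and one collision for each of its edges.

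There are transfers along the edges of the tree, each of size at most $\|z\|_1$, whose total effect is to cancel $z$. Let $z^{(l)}$ be $z$ modified by the transfers attached to the first $l$ collisions. Then $\|z^{(l)}\|_\infty\le\delta:=Ns_1^{1/3}$, and the last of these vectors is zero.

We try to keep $\tilde E-E=z^{(l)}$ after the $l$-th collision. Suppose this has succeeded so far, and that the $l$-th pair $(i,j)$ has total energy $E_{ij}$ in the first system. The new $E_i$ has the arcsine law on $[0,E_{ij}]$. The new $\tilde E_i-z_i^{(l)}$ has the arcsine law on $[-z_i^{(l)},E_{ij}+z_j^{(l)}]$. These laws are at total variation distance at most $C(\delta/E_{ij})^{1/2}$. To see this, rescale to $E_{ij}=1$ and assume that $\delta$ is small. The points within $2\delta$ of the endpoints carry mass $O(\sqrt\delta)$, and at distance $x\ge2\delta$ from the endpoints the densities differ by $O(\delta x^{-3/2})$.

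Use a maximal coupling at each collision, and independent angles after a failure. Both systems then have the correct law. By \eqref{E:minE}, all the $E_{ij}$ exceed $\sqrt\delta$ with probability $1-o(1)$. The probability of a failure is thus at most $o(1)+C\delta^{1/4}N\log N=o(1)$. If there is no failure, the final energies agree. So do the signs, because every particle has collided.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tv}]
If $\tilde v$ has density $G_{s_1}$, then $\E|\tilde v-v|^2\le2Ns_1$. So $\tilde v$ satisfies the hypothesis of Lemma~\ref{L:couple} with probability $1-o(1)$. Since $t>3\log N$, that lemma, Proposition~\ref{P:heat} and Pinsker's inequality give
\begin{equation}\label{E:cont}
\eps_N:=\sup_v\|P_t(v,\cdot)-\sigma\|_{\TV}\longrightarrow0 .
\end{equation}

It remains to pass to discrete time. Write $\mu_k=Q^k(v,\cdot)$, so that $P_t(v,\cdot)=\sum_kp_k\mu_k$ with Poisson weights $p_k$ of mean $Nt$. By the Hahn decomposition there is a set $A$ on which $P_t(v,\cdot)\le2\sigma$ and for which $P_t(v,A^c)\le2\eps_N$. The integers with $|k-Nt|\le\sqrt{Nt}$ carry more than half of the Poisson mass, and each has $p_k\ge1/(C\sqrt{Nt})$. For one of them $\mu_k(A^c)\le4\eps_N$. The restriction of this $\mu_k$ to $A$ has a density $f\le C\sqrt{Nt}$, so that $\|f\|_2\le C(Nt)^{1/4}$.

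The operator $Q$ is an average of orthogonal projections. Hence $0\le Q\le1$ and $\|Q^{n+j}-Q^n\|\le j/n$ on $L^2(\sigma)$. If $l$ and $l'$ are within $N^{0.6}$ of $N(t+1)$, they exceed $k$ by at least $N/2$, and so
\[
\|\mu_l-\mu_{l'}\|_{\TV}\le8\eps_N+CN^{-0.4}(Nt)^{1/4}\longrightarrow0 .
\]
Up to a mass $o(1)$, the measure $P_{t+1}(v,\cdot)$ is a mixture of these $\mu_l$. By \eqref{E:cont} it is within $\eps_N$ of $\sigma$. Hence $\|\mu_{\lceil N(t+1)\rceil}-\sigma\|_{\TV}\to0$, uniformly in $v$. The distance to $\sigma$ does not increase with the number of collisions, and $c$ can be taken arbitrarily close to $c_*$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:5}

The time of order $N$ suggested by the entropy production constant does not occur in the relaxation of any state. Regular states with enough moments relax at the rate set by the spectral gap, with no help from a reservoir. The delays that we found for fast particles are all determined by the function $\lambda$. Its slope at $p=1$ gives the worst-case entropy decay time, its values give the rate under a moment assumption, and its tangent through the origin gives the mixing time.

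Several questions remain. We have not treated the endpoint $r=\rho(p)$ in Theorem~\ref{T:rate}, or the window of the cutoff in Theorem~\ref{T:tv}. We do not know whether the gradient hypotheses of Theorem~\ref{T:rate} can be replaced by a bound such as $F\le C^N$, which would also exclude the example at the end of Section~\ref{sec:3}. This seems to require a quantitative smoothing estimate for the collisions.

Our proofs use the uniform distribution of the scattering angle, which makes $Q_{ij}$ a projection, and the closed evolution \eqref{E:exch} of the energies. For general angular laws, and for Maxwell molecules in three dimensions, we expect analogous results with the corresponding function $\lambda$. The reduction to subsystems in Theorem~\ref{T:prod} should carry over, but the transport of gradients would need a new argument.

\end{document}
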